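\documentclass[11pt]{amsart}
\usepackage{amssymb,a4wide}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Vbb}{\mathbb{V}}
\newcommand{\Lbb}{\mathbb{L}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Ub}{\mathbf{U}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\sm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
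\numberwithin{equation}{section}

\begin{document}
\title[The Burau representation of the infinite braid group]{The Burau representation of the infinite braid group: image and arithmeticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 2$. Every matrix in the image of the Burau representation $\B_n\to\GL_n(\Z[t^{\pm1}])$ fixes a vector and preserves a linear form and Squier's Hermitian form. Birman asked in 1974 for a description of this image. Salter proved that for $n\geq5$ these conditions describe it modulo every power of $t-1$, and they are known to be insufficient for $n=3$. We prove that every matrix satisfying them is exactly the Burau matrix of a braid, once enough strands are added. This determines the image of the infinite braid group and solves the stable form of Birman's problem. We also prove that the specialization at a reciprocal algebraic integer which is not a root of unity, for instance a Salem number, is arithmetic for all large $n$.
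\end{abstract}
\maketitle

\section{Introduction}
\subsection{The infinite cyclic cover of the disc and the Burau representation}
Let $\B_n$ be the braid group on $n$ strands, with its usual generators $\sigma_1,\dots,\sigma_{n-1}$, and let $\B_\infty$ be the union of the $\B_n$. Put $\Lambda:=\Z[t,t^{-1}]$ and $\mu:=1-t$, and let $w\mapsto\bar w$ be the involution of $\Lambda$ sending $t$ to $t^{-1}$.

The action of $\B_n$ on the homology of the infinite cyclic cover of the $n$-punctured disc gives the {\em Burau representation} $\beta:\B_n\to\GL_n(\Lambda)$. In coordinates, $\beta(\sigma_i)$ changes only the $i$-th and $(i+1)$-th entries of a vector, by the rule
\begin{equation}\label{eq:move}
(a,b)\longmapsto(\mu a+tb,\ a).
\end{equation}
Let $\Vbb$ be the free $\Lambda$-module with basis $e_1,e_2,\dots$, and identify $\Lambda^n$ with the span of $e_1,\dots,e_n$. A matrix in $\GL_n(\Lambda)$ acts on $\Vbb$, fixing $e_i$ for $i>n$. We thus obtain a representation $\beta$ of $\B_\infty$ on $\Vbb$, whose image we denote by $\Bcal$.

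The matrices $\beta(\sigma_i)$, $i<n$, fix $\mathbf 1_n:=e_1+\dots+e_n$ and preserve the linear form $\epsilon(x):=\sum_it^{i-1}x_i$. The module $\Lbb:=\ker\epsilon$ has the basis
$$\alpha_i:=e_i-t^{-1}e_{i+1},\qquad i\geq1,$$
and $\Lbb_n:=\Lbb\cap\Lambda^n$ is spanned by $\alpha_1,\dots,\alpha_{n-1}$. Define a pairing $\Lbb\times\Vbb\to\Lambda$, antilinear in the first variable and linear in the second, by
\begin{equation}\label{eq:pairing}
(\alpha_i,x):=t(x_i-x_{i+1}).
\end{equation}
Up to a scalar, its restriction to $\Lbb_n$ is the invariant Hermitian form found by Squier~\cite{Sq}.

The kernel of $\beta$ is non-trivial for $n\geq5$ by the work of Moody, Long--Paton and Bigelow \cite{Moo,LP,Big}. About the image, Birman \cite[Problem 14]{Bir} asked
\begin{flushleft}
(Q1) \hspace{1cm} Which matrices with Laurent polynomial entries are Burau matrices of braids?
\end{flushleft}
Salter~\cite{Sal} asked whether the invariants just listed give the answer. He proved that for $n\geq5$ they do so approximately: the image is dense, for the $(t-1)$-adic topology, in the group that they define. Lee~\cite{Lee} then showed that the answer to Salter's question is negative for $n=3$.

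One can also replace $t$ by an algebraic number $\theta$. Write $\beta_\theta$ for the resulting representation on $\Lbb_n\otimes\Q(\theta)$.
\begin{flushleft}
(Q2) \hspace{1cm} When does $\beta_\theta(\B_n)$ contain an arithmetic subgroup of the special unitary group?
\end{flushleft}
At roots of unity, $\beta_\theta$ comes from finite cyclic covers of the sphere (see McMullen~\cite{McM}). Arithmeticity is then due to A'Campo~\cite{AC} for $\theta=-1$, and to Venkataramana~\cite{V14} for $\theta$ of order $d\geq 3$ and $n>2d$. Menet and Nguyen~\cite{MN} treated cyclic covers with general exponents. Scherich~\cite{Sch} used Salem numbers to produce discrete real specializations.

\subsection{Statement of the results}
We give a complete answer to (Q1) for $\B_\infty$, and we answer (Q2) for large $n$ beyond roots of unity.

\begin{Definition}
Let $\Ub_n$ be the group of all $A\in\GL_n(\Lambda)$ such that
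\begin{itemize}
\item[(i)] $A\mathbf 1_n=\mathbf 1_n$,
\item[(ii)] $\epsilon(Ax)=\epsilon(x)$ for all $x\in\Lambda^n$,
\item[(iii)] $(Av,Aw)=(v,w)$ for all $v,w\in\Lbb_n$.
\end{itemize}
A {\em root} is a vector $v\in\Lbb$ with $(v,v)=1+t$.
\end{Definition}

Up to conventions, $\Ub_n$ is the group considered by Salter. The further condition that $A$ become a permutation matrix at $t=1$ is automatic (Lemma~\ref{lm:Q}).

\begin{MainTheorem}\label{th:image}
Let $n\geq2$ and $A\in\GL_n(\Lambda)$. Then $A\in\Ub_n$ if and only if there are $N\geq n$ and a braid $\gamma\in\B_N$ with $\beta(\gamma)=A\oplus I_{N-n}$. Consequently
$$\beta(\B_\infty)=\bigcup_{n\geq2}\Ub_n .$$
\end{MainTheorem}

\begin{Remark}
The number $N$ depends on $A$, and Lee's result shows that one cannot always take $N=n$. We do not determine $\beta(\B_n)$ for a fixed $n$. What the theorem shows is that every further obstruction to being a Burau matrix disappears when strands are added.
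\end{Remark}

The proof of Theorem~\ref{th:image} rests on the following statement.

\begin{MainTheorem}\label{th:roots}
Every root is of the form $\pm t^k\beta(\gamma)\alpha_1$ with $k\in\Z$ and $\gamma\in\B_\infty$.
\end{MainTheorem}

The last main result concerns (Q2).

\begin{MainTheorem}\label{th:arith}
Let $\theta$ be an algebraic integer which is Galois conjugate to $\theta^{-1}$ and is not a root of unity. Then for all sufficiently large $n$, the group $\beta_\theta(\B_n)$ contains a finite index subgroup of $\SU(\Lbb_n\otimes\Z[\theta])$.
\end{MainTheorem}

For example, if $\theta=(3+\sqrt5)/2$ and $n$ is large, then $\beta_\theta(\B_n)\cap\SL_{n-1}(\R)$ is a lattice in $\SL_{n-1}(\R)$.

\medskip

Our argument has a parallel in the method of Menet and Nguyen \cite[\S\S7--8]{MN}, which extends that of \cite{V14}. They choose a subdisc on which the exponents of the cover add up to zero. This subdisc yields one non-trivial translation, and the braid groups of subdiscs spread it to a full lattice of translations. Margulis' criterion \cite{BM} then gives arithmeticity.

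Over $\Lambda$ there is no such subdisc, and the form has no non-zero isotropic vector. We impose a zero-sum condition on a {\em vector} instead of on the cover: a subdisc is {\em neutral} for $x\in\Vbb$ if the weighted sum $\epsilon$ of the entries of $x$ inside it vanishes. One neutral subdisc again gives one translation, now of a single entry of a vector, and braids supported near the subdisc spread it to the whole ideal $\mu^2\Lambda$. The outcome is an exact interpolation theorem (Proposition~\ref{prop:interp}), which we use in place of an arithmeticity criterion. Theorem~\ref{th:arith} is then obtained by the horospherical argument of \cite{V14,MN}.

\medskip

Several other ideas have precedents. The cancellation that produces a neutral subdisc is of the kind found in \cite{Moo,LP,Big}. Adding many auxiliary strands in order to control a braid orbit is the principle of the Conway--Parker theorem (see \cite{FV}). Writing a root as a difference of two known roots is standard for vanishing lattices \cite{Jan,Eb}. The description of an isometry by a non-symmetric form goes back to Wall~\cite{Wall}.

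\subsection{Outline}
In \S\ref{sec:prelim} we fix notation. In \S\ref{sec:neutral} we construct neutral subdiscs, and deduce that finitely many entries of a vector in the orbit of $\alpha_1$ can be prescribed almost freely. Theorem~\ref{th:roots} is proved in \S\ref{sec:roots}.

In \S\ref{sec:systems} we study the isometries attached to invertible matrices over $\Lambda$. Interpolation lets us perform row operations on these matrices, so the computation of $K_1(\Lambda)$ shows that such isometries are products of reflections in roots. In \S\ref{sec:proofA} we reduce an arbitrary element of $\Ub_n$ to this case, using the fact that every Blanchfield form comes from a Seifert matrix. Theorem~\ref{th:arith} is proved in \S\ref{sec:arith}.

\section{Basic properties of the representation}\label{sec:prelim}
The symbol $\equiv$ denotes congruence modulo $\mu$ unless another modulus is given. For a matrix $Z$ over $\Q(t)$, let $Z^*$ be its conjugate transpose and put $Z^\dagger:=tZ^*$. In particular $w^\dagger=t\bar w$ for a scalar $w$. We use repeatedly that $t\bar\mu=-\mu$.

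From \eqref{eq:pairing} we get $(\alpha_i,\alpha_i)=1+t$, $(\alpha_i,\alpha_{i+1})=-t$, $(\alpha_{i+1},\alpha_i)=-1$, and $(\alpha_i,\alpha_j)=0$ for $|i-j|>1$. Hence
$$(y,x)=(x,y)^\dagger\qquad\text{for all }x,y\in\Lbb.$$
At $t=1$ the pairing is the standard scalar product. For $v\in\Lbb_n$, the value $(v,x)$ depends only on the first $n$ entries of $x$ modulo $\Lambda\mathbf 1_n$, and the induced pairing between $\Lbb_n$ and $\Lambda^n/\Lambda\mathbf 1_n$ is perfect.

A tuple $F=(f_1,\dots,f_r)$ of vectors of $\Lbb$ is regarded as a matrix with columns $f_i$. We write $F^\sharp:\Vbb\to\Lambda^r$ for the map $x\mapsto((f_i,x))_i$, so that $F^\sharp F$ is the Gram matrix. We say that $F$ is {\em split} if it is a basis of a direct summand of $\Lbb$. If $F$ is split and lies in $\Lbb_n$, then $F^\sharp(\Lambda^n)=\Lambda^r$.

\begin{Lemma}\label{lm:Q}\hfill
\begin{itemize}
\item[(a)] Let $F$ be a tuple in $\Lbb$, let $G=F^\sharp F$, and let $Q$ be a matrix over $\Lambda$ with
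\begin{equation}\label{eq:Q}
Q^*+tQ=Q^*GQ.
\end{equation}
Then $1-FQF^\sharp$ preserves the pairing $\Lbb\times\Vbb\to\Lambda$.
\item[(b)] Every $A\in\Ub_n$ is of this form with $F=(\alpha_1,\dots,\alpha_{n-1})$. Moreover $I-GQ$ is invertible over $\Lambda$, and $A(1)$ is a permutation matrix.
\end{itemize}
\end{Lemma}
\begin{proof}
Let $A=1-FQF^\sharp$, $x\in\Lbb$, $y\in\Vbb$, $\xi=F^\sharp x$ and $\eta=F^\sharp y$. Then
$$(Ax,Ay)-(x,y)=\xi^*(Q^*GQ-Q^*-tQ)\eta,$$
which gives (a).

For (b), conditions (i) and (ii) say that $1-A$ factors through a map $\Lambda^n/\Lambda\mathbf 1_n\to\Lbb_n$. This defines $Q$. Since $\det G\neq0$, condition (iii) and the formula above give \eqref{eq:Q}. The matrix $I-GQ$ represents the automorphism of $\Lambda^n/\Lambda\mathbf 1_n$ induced by $A$. Finally, $A(1)$ is an integral orthogonal matrix fixing $\mathbf 1_n$, so it is a permutation matrix.
\end{proof}

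For a root $v$, the {\em reflection} $R_vx:=x-(v,x)v$ preserves the pairing, and
\begin{equation}\label{eq:refl}
R_vv=-tv,\qquad R_v^{-1}x=x-t^{-1}(v,x)v,\qquad R_v^2x=x-\mu(v,x)v.
\end{equation}
We have $\beta(\sigma_i)=R_{\alpha_i}$, and therefore $\beta(\B_n)\subset\Ub_n$. Call a root {\em geometric} if it has the form described in Theorem~\ref{th:roots}. The reflection in a geometric root is conjugate in $\Bcal$ to $\beta(\sigma_1)$, so it belongs to $\Bcal$.

\begin{Lemma}\label{lm:root}
A root $v$ spans a direct summand of $\Lbb$, and $v\equiv e_j-e_k$ for some $j\neq k$.
\end{Lemma}
\begin{proof}
The integral vector $v(1)$ has norm $2$ and sum $0$, which gives the second assertion. Suppose that $v\in\mathfrak m\Lbb$ for a maximal ideal $\mathfrak m$. Then $1+t=(v,v)\in\mathfrak m$, so $\mathfrak m=(p,1+t)$ for a prime $p$, and $\bar{\mathfrak m}=\mathfrak m$. It follows that $1+t\in\mathfrak m^2$, which is false.
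\end{proof}

\section{Neutral subdiscs and roots with prescribed entries}\label{sec:neutral}
\subsection{Moves}
We write a vector of $\Vbb$ as a word whose entries are attached to the strands, and write $x\sim y$ if $y\in\Bcal x$. The symbol $*$ stands for an unspecified finite word, possibly empty, and $c^{[m]}$ for $m$ consecutive entries equal to $c$.

The move \eqref{eq:move} and its inverse are
$$(a,b)\mapsto(\mu a+tb,\ a),\qquad (a,b)\mapsto(b,\ t^{-1}a+\bar\mu b).$$
In the first, $a$ passes {\em over} $b$ to the right, or equivalently $b$ passes {\em under} $a$ to the left. In the second, $b$ passes over $a$ to the left, or equivalently $a$ passes under $b$ to the right. We need two rules.
\begin{itemize}
\item[$\bullet$] An entry that passes over other entries keeps its value. So any entry can be carried to any position, and only the entries that it crosses are changed.
\item[$\bullet$] If $b$ passes under $c^{[m]}$, then these $m$ entries are unchanged, and $b$ becomes
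\begin{equation}\label{eq:under}
t^mb+(1-t^m)c\quad\text{(to the left)},\qquad t^{-m}b+(1-t^{-m})c\quad\text{(to the right)}.
\end{equation}
\end{itemize}

Two adjacent entries form a {\em neutral pair} if they are of the form $(a,-t^{-1}a)$. Such a pair can be rescaled without affecting anything else.

\begin{Lemma}\label{lm:phase}
For every unit $u=\pm t^k$, some braid on three strands takes $(a,-t^{-1}a,0)$ to $(ua,-t^{-1}ua,0)$.
\end{Lemma}
\begin{proof}
The generator $\sigma_1$ multiplies the pair by $-t$. If the zero passes under the pair to the left, it becomes $\mu a+t\mu(-t^{-1}a)=0$. If it then returns over the pair, it multiplies the pair by $t$. The elements $-t$ and $t$ generate the group of units.
\end{proof}

\subsection{Entries that can be emitted}
\begin{Definition}
Let $\Ecal$ be the set of $b\in\Lambda$ with the following property: for every unit $p$ there is a unit $p'$ such that $(p,0,0,\dots)\sim(b,*,p',0,0,\dots)$.
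\end{Definition}

\begin{Lemma}\label{lm:closure}\hfill
\begin{itemize}
\item[(a)] The set $\Ecal$ contains $0$ and is stable under multiplication by units.
\item[(b)] If $b_1,\dots,b_r\in\Ecal$ and $p$ is a unit, then $(p,0,\dots)\sim(b_1,\dots,b_r,*,p',0,\dots)$ for some unit $p'$.
\item[(c)] If $b,c\in\Ecal$, then $b+\mu c\in\Ecal$.
\end{itemize}
\end{Lemma}
\begin{proof}
We have $(p,0)\sim(0,t^{-1}p)$, and the moves are linear. This proves (a). For (b), apply the definition repeatedly to the tail of the word, and carry each $b_i$ to the left over the unspecified entries. For (c), use (b) to produce $(c,t^{-1}b)$ and apply \eqref{eq:move}.
\end{proof}

The next lemma creates a neutral pair while keeping a unit at the end of the word.

\begin{Lemma}\label{lm:gadget}
For every $m\geq1$ we have $\mu(1-t^m)\in\Ecal$.
\end{Lemma}
\begin{proof}
Start from $(p,0,\dots)$. Let $p$ pass to the right under $m+3$ zeros, so that it becomes a unit $q$. Let $m$ further zeros pass to the left under $q$. The word is now
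$$(0^{[m+3]},\ (\mu q)^{[m]},\ q,\ 0,\dots).$$
Move the last zero of the initial block to the right, first over the entries $\mu q$ and then under $q$. With $c:=t\mu q$ and $d:=\bar\mu q$, we obtain
$$(0^{[m+2]},\ c^{[m]},\ q,\ d,\ 0,\dots).$$

{\em Left of $q$.} Let the last zero of the initial block pass to the right under $c^{[m]}$, return over these $m$ entries, and pass to the left under the remaining $m+1$ zeros. By \eqref{eq:under} its value is then
$$a:=t^{m+1}(1-t^{-m})c=-t^2(1-t^m)\mu q.$$
Carry it to the right until it is immediately to the left of $q$.

{\em Right of $q$.} Let $m$ zeros pass to the left under $d$, so that each becomes $\mu d$. Then let $d$ pass to the left under these entries. It becomes $t^md+(1-t^m)\mu d=(1-t+t^{m+1})d$. Let it continue to the left under $q$. Since $td=-\mu q$, its final value is
$$\mu q-(1-t+t^{m+1})\mu q=t(1-t^m)\mu q=-t^{-1}a.$$

The word is now $(*,a,-t^{-1}a,q,*,0,\dots)$. Carry $q$ to the right over the second block $*$. Then carry a zero to the left, over $q$ and over this block. We obtain
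$$(*,\ a,\ -t^{-1}a,\ 0,\ *,\ t^{-1}q,\ 0,\dots).$$
By Lemma~\ref{lm:phase} we can replace $a$ by $\mu(1-t^m)$. Finally we carry this entry to the first position.
\end{proof}

\begin{Corollary}\label{cor:E}
We have $\mu^2\Lambda\subset\Ecal$.
\end{Corollary}
\begin{proof}
By Lemma~\ref{lm:gadget} with $m=1$, all the elements $\pm t^k\mu^2$ lie in $\Ecal$. Lemma~\ref{lm:closure}(c) then gives $\Ecal+\mu^3\Lambda\subset\Ecal$. The elements $0$ and $\pm\mu(1-t^m)$ of $\Ecal$ represent all classes of $\mu^2\Lambda/\mu^3\Lambda$, because $\mu(1-t^m)\equiv m\mu^2 \bmod \mu^3$.
\end{proof}

\subsection{Interpolation}
\begin{Proposition}\label{prop:interp}
Let $b\in\Lambda^N$ satisfy $b\equiv\pm e_j$. Then there is a geometric root $y$ such that
\begin{itemize}
\item[(i)] the first $N$ entries of $y$ are those of $b+\lambda\mathbf 1_N$, for some $\lambda\equiv0$;
\item[(ii)] the last non-zero entry of $y$ is a unit, and its index is greater than $N$.
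\end{itemize}
\end{Proposition}
\begin{proof}
The statement is unchanged if we multiply $b$ by $-1$, apply an element of $\beta(\B_N)$, or add an element of $\mu\Lambda\mathbf 1_N$. So we may assume that $b\equiv e_1$.

Modulo $\mu^2$, the generators $\sigma_2,\dots,\sigma_{N-1}$ simply permute $b_2,\dots,b_N$, and $\sigma_1^{\pm2}$ adds $\pm\mu$ to $b_2$. We can therefore arrange that $b_2,\dots,b_N\in\mu^2\Lambda$. We have $b_1\equiv t^k\bmod\mu^2$ for some $k$. After subtracting $(b_1-t^k)\mathbf 1_N$, we have $b_1=t^k$.

Now apply Lemma~\ref{lm:closure}(b) and Corollary~\ref{cor:E} to $t^k\alpha_1=(t^k,-t^{k-1},0,\dots)$, leaving the first strand fixed. This gives $t^k\alpha_1\sim(t^k,b_2,\dots,b_N,*,p',0,\dots)$ with $p'$ a unit.
\end{proof}

\begin{Corollary}\label{cor:one}
Let $F$ be a split tuple of $r$ vectors. Let $z\in\Lambda^r$ be a row vector congruent to $\eta$ times the $j$-th row of $F$, where $\eta=\pm1$. (This row may be zero.) For every large $N$ there is a geometric root $y$ satisfying (ii) above, with
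$$y^\sharp F=z,\qquad y\equiv\eta(e_j-e_k)\quad\text{for some }k>N.$$
The tuple $(F,y)$ is split.
\end{Corollary}
\begin{proof}
Take $N\geq j$ such that $F$ lies in $\Lbb_N$. We have $F^\sharp(\eta e_j)\equiv z^\dagger$ and $F^\sharp(\Lambda^N)=\Lambda^r$. So there is $b\in\Lambda^N$ with $b\equiv\eta e_j$ and $F^\sharp b=z^\dagger$. Let $y$ be given by Proposition~\ref{prop:interp}. Then $F^\sharp y=z^\dagger$, that is, $y^\sharp F=z$. The congruence for $y$ follows from Lemma~\ref{lm:root}. The tuple $(F,y)$ is split because $y$ has a unit entry in a row where $F$ vanishes.
\end{proof}

Call a square matrix {\em admissible} if it is upper or lower triangular and each of its diagonal entries is $1$ or $t$.

\begin{Corollary}\label{cor:frames}
Let $F$ be a split tuple of $r$ vectors, and let $Z$ be an $s\times r$ matrix whose rows are congruent to rows of $F$ with pairwise distinct indices. Let $T$ be an admissible $s\times s$ matrix with $T\equiv I$. Then there is a tuple $Y$ of $s$ geometric roots such that $(F,Y)$ is split and
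$$Y^\sharp F=Z,\qquad Y^\sharp Y=T+T^\dagger.$$
\end{Corollary}
\begin{proof}
Let $j_1,\dots,j_s$ be the indices. Choose $y_1,\dots,y_s$ in turn, applying Corollary~\ref{cor:one} to $(F,y_1,\dots,y_{i-1})$ with $j=j_i$ and $N\geq\max_lj_l$. The congruence hypothesis holds at each step. Indeed, for $l<i$, the required value of $(y_i,y_l)$ and the $j_i$-th entry of $y_l$ are both divisible by $\mu$.
\end{proof}

\section{Transitivity on roots}\label{sec:roots}
\subsection*{Proof of Theorem~\ref{th:roots}}
Let $v\in\Lbb_n$ be a root. After applying a braid, we may assume that $v\equiv e_1-e_n$. A {\em certificate} is a pair $(A,b)\in\Bcal\times\Vbb$ such that
$$b\equiv e_1\qquad\text{and}\qquad b-Ab=v.$$
Its {\em value} is $c:=(v,b)$. We will show that there is a certificate of value $1$, and that this forces $v$ to be geometric.

\begin{Claim}\label{clm:exist}
Certificates exist, and the value of any certificate is $1+\mu h$ with $h=\bar h$.
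\end{Claim}
\begin{proof}
Let $A=\beta(\sigma_{n-1}\cdots\sigma_1)$, so that $Ax=(\mu x_1+tx_2,\dots,\mu x_1+tx_n,x_1)$ for $x\in\Lambda^n$. When $x_1=0$ we have $x-Ax=-t\sum_{i\geq2}x_i\alpha_{i-1}$. Hence $(1-A)\Lambda^n=\Lbb_n$. Since $e_1-Ae_1\equiv v$, there is $b\equiv e_1$ with $b-Ab=v$.

Now let $(A,b)$ be any certificate. Changing one entry of $b$ of large index, we obtain $x\in\Lbb$ with $Ax=x-v$ and $(v,x)=c$. The equality $(Ax,Ax)=(x,x)$ gives $c+c^\dagger=1+t$. Thus $c(1)=1$, and writing $c=1+\mu h$ we get $h=\bar h$.
\end{proof}

\begin{Claim}\label{clm:shift}
Let $w=1$ or $w=1-t^k$. If there is a certificate of value $c$, then there are certificates of values $c+\mu w\bar w$ and $c-\mu w\bar w$.
\end{Claim}
\begin{proof}
Let $(A,b)$ be a certificate of value $c$. Choose $N\geq n$ with $A\in\beta(\B_N)$ and $b\in\Lambda^N$. Put
$$\delta_+:=-t^{-1}\mu w,\qquad\delta_-:=t^{-1}w,$$
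and let $\delta$ be one of these two elements.

By Lemma~\ref{lm:root}, we can apply Corollary~\ref{cor:one} to $F=(v)$ and $z=w$. We choose $(j,\eta)$ as follows, and enlarge $N$ if necessary.
\begin{itemize}
\item[$\bullet$] If $w\equiv0$, take $j>n$ and $\eta=1$.
\item[$\bullet$] If $w=1$ and $\delta=\delta_+$, take $(j,\eta)=(n,-1)$.
\item[$\bullet$] If $w=1$ and $\delta=\delta_-$, take $(j,\eta)=(1,1)$.
\end{itemize}
In each case we get a geometric root $y$ with $(y,v)=w$ and $(y,b)\equiv\delta$.

Let $M>N$ be the index of the last non-zero entry of $y$. This entry is a unit, so the coefficient of $\alpha_{M-1}$ in $y$ is a unit, and so is $(y,e_M)$. Hence there is $b'\in b+\mu\Lambda e_M$ with $(y,b')=\delta$. We still have $Ab'=b'-v$ and $(v,b')=c$.

If $\delta=\delta_+$, put $b''=R_yb'=b'-\delta y$ and $A''=R_y^2AR_y^{-1}$. By \eqref{eq:refl},
$$b''-A''b''=v+(-\delta+\mu(\delta-w))y=v,\qquad (v,b'')=c-\delta t\bar w=c+\mu w\bar w.$$
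If $\delta=\delta_-$, put $b''=R_y^2b'=b'-\mu\delta y$ and $A''=R_yAR_y^{-2}$. Then
$$b''-A''b''=v+(-\mu\delta+\delta-w)y=v,\qquad (v,b'')=c-\mu\delta t\bar w=c-\mu w\bar w.$$
In both cases $A''\in\Bcal$ and $b''\equiv e_1$.
\end{proof}

Every $h$ with $h=\bar h$ is an integral combination of $1$ and the elements $(1-t^k)(1-t^{-k})$. So the two claims provide a certificate $(A,b)$ of value $1$. Choose $N\geq n$ with $A\in\beta(\B_N)$ and $b\in\Lambda^N$, and let $x$ be the geometric root attached to $b$ by Proposition~\ref{prop:interp}. Then $Ax=x-v$ and $(v,x)=1$, so $(x,v)=t$. Therefore
$$R_xAx=R_xx-R_xv=-tx-(v-tx)=-v.$$
Since $R_xA\in\Bcal$, the root $v$ is geometric. \qed

\section{Seifert systems}\label{sec:systems}
\begin{Definition}
A {\em Seifert system} is a pair $(F,S)$, where $F$ is a tuple of $r$ vectors of $\Lbb$ (not necessarily independent), $S\in\GL_r(\Lambda)$, and $S+S^\dagger=F^\sharp F$. We put
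$$[F,S]:=1-FS^{-1}F^\sharp.$$
\end{Definition}
The matrix $Q=S^{-1}$ satisfies \eqref{eq:Q}, and $[F,S^\dagger]$ is inverse to $[F,S]$. Thus $[F,S]\in\Ub_N$ for large $N$.

\begin{Lemma}\label{lm:rules}\hfill
\begin{itemize}
\item[(a)] For $P\in\GL_r(\Lambda)$ we have $[FP,P^*SP]=[F,S]$.
\item[(b)] For two Seifert systems we have
$$[F_2,S_2]\,[F_1,S_1]=\left[(F_1,F_2),\begin{pmatrix}S_1&0\\F_2^\sharp F_1&S_2\end{pmatrix}\right].$$
\item[(c)] If the matrix $(P_1,P_2)$ is invertible and $P_1^*SP_2=0$, then
$$[F,S]=[FP_2,P_2^*SP_2]\,[FP_1,P_1^*SP_1].$$
\item[(d)] If $S$ is admissible, then $[F,S]\in\Bcal$.
\end{itemize}
\end{Lemma}
\begin{proof}
Part (a) is immediate, and (b) follows by inverting the block triangular matrix. Part (c) is a combination of (a) and (b). If $S$ is admissible, then (c) writes $[F,S]$ as a product of factors $[f,1]=R_f$ and $[f,t]=R_f^{-1}$, where $f$ is a root. These belong to $\Bcal$ by Theorem~\ref{th:roots}.
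\end{proof}

Let $e_{ij}(x)$ denote the usual elementary matrices.

\begin{Lemma}\label{lm:K1}
Let $E\in\GL_r(\Lambda)$ satisfy $E\equiv I$. For some $s$, the matrix $E\oplus I_s$ lies in the group $\Delta$ generated by the $e_{ij}(x)$ with $x\in\mu\Lambda$ and by the diagonal matrices whose entries are powers of $t$.
\end{Lemma}
\begin{proof}
By \cite{BHS}, $K_1(\Lambda)=\{\pm t^k\}$. So for some $s$, the matrix $E\oplus I_s$ is a product of elementary and diagonal matrices. It then lies in the group generated by $\GL_{r+s}(\Z)$ and $\Delta$. It is enough to show that $\GL_{r+s}(\Z)$ normalizes $\Delta$. Indeed, $E\oplus I_s$ then lies in a coset $\Delta P$ with $P$ integral, and setting $t=1$ gives $P=I$.

Signed permutation matrices normalize $\Delta$. The usual commutator formulas show that conjugation by $e_{12}(1)$ sends each generator of $\Delta$ into $\Delta$, except possibly $e_{21}(x)$. The conjugate of $e_{21}(x)$ is $z(x)=\sm{1+x&-x\\x&1-x}$, which is additive in $x$. For $x=t^k-1$ we have
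$$z(x)=e_{21}(t^{-k}x)\,\mathrm{diag}(t^k,t^{-k})\,e_{12}(-t^{-k}x)\in\Delta,$$
and these elements $x$ generate $\mu\Lambda$ additively.
\end{proof}

\begin{Proposition}\label{prop:split}
If $(F,S)$ is a Seifert system and $F$ is split, then $[F,S]\in\Bcal$.
\end{Proposition}
\begin{proof}
Say that a Seifert system with $F$ split is {\em normalized} if $S(1)$ is upper unitriangular and the rows of $-S$ are congruent to rows of $F$ with pairwise distinct indices.

\begin{Claim}
After a change of basis as in Lemma~\ref{lm:rules}(a), the system is normalized.
\end{Claim}
\begin{proof}
We work at $t=1$. There $[F,S]$ is a permutation $\pi$, and $1-\pi=FS^{-1}F^T$. Since $F$ is split, its columns form a basis of the image of $1-\pi$.

List the elements of each non-trivial cycle of $\pi$ in cyclic order, omitting the last one, and concatenate these lists into $j_1,\dots,j_r$. After a change of basis in $\GL_r(\Z)$ we have $f_i=e_{j_i}-e_{\pi(j_i)}=(1-\pi)e_{j_i}$. Then $F^Te_{j_i}$ is the $i$-th column of $S$. As $S^T=F^TF-S$, the $i$-th column of $S^T$ is $F^T(f_i-e_{j_i})=-F^Te_{\pi(j_i)}$. So the $i$-th row of $-S$ is the row of $F$ of index $\pi(j_i)$. In particular $S_{ii}=1$, and the only other possible non-zero entry in this row is $S_{i,i+1}=-1$.
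\end{proof}

\begin{Claim}\label{clm:rowop}
Let $(F,S)$ be normalized, and let $T,W$ be admissible $r\times r$ matrices congruent to $I$. Then there is a normalized system $(F',S')$ with
$$S'=(T^{-1}W)^*S\qquad\text{and}\qquad[F',S']\in\Bcal\,[F,S]\,\Bcal.$$
\end{Claim}
\begin{proof}
Put $Z:=W-T-S$, so that $Z\equiv-S$. Let $Y$ be given by Corollary~\ref{cor:frames}. By Lemma~\ref{lm:rules}(b),
$$[Y,T]\,[F,S]=[(F,Y),\Sigma],\qquad\Sigma:=\begin{pmatrix}S&0\\Z&T\end{pmatrix}.$$
Let $P_1=\sm{I\\I}$ and $P_2=\sm{I\\I-T^{-1}W}$. The matrix $(P_1,P_2)$ is invertible, and $\Sigma P_2=\sm{S\\-S}$. Hence
$$P_1^*\Sigma P_1=W,\qquad P_1^*\Sigma P_2=0,\qquad P_2^*\Sigma P_2=(T^{-1}W)^*S.$$
Put $F':=F+Y(I-T^{-1}W)$. Lemma~\ref{lm:rules}(c) gives
$$[Y,T]\,[F,S]=[F',S']\,[F+Y,W].$$
The factors $[Y,T]$ and $[F+Y,W]$ lie in $\Bcal$ by Lemma~\ref{lm:rules}(d). The tuple $F'$ is split because $(F,Y)$ is. Finally $F'\equiv F$ and $S'\equiv S$, so $(F',S')$ is normalized.
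\end{proof}

Take $E=S(1)S^{-1}$ in Lemma~\ref{lm:K1}. Multiply $[F,S]$ by the reflections in $\alpha_m,\alpha_{m+2},\dots,\alpha_{m+2s-2}$, with $m$ large. This replaces $S$ by $S\oplus I_s$ and keeps the system normalized, so we may assume that $E\in\Delta$.

Every $e_{ij}(x)$ with $x\in\mu\Lambda$, and every matrix $\mathrm{diag}(1,\dots,t^{\pm1},\dots,1)$, is of the form $(T^{-1}W)^*$. Repeated use of Claim~\ref{clm:rowop} therefore leads to a system with matrix $ES=S(1)$. This matrix is admissible, and Lemma~\ref{lm:rules}(d) completes the proof.
\end{proof}

\section{Proof of the description of the image}\label{sec:proofA}
\subsection{Blanchfield forms}
We use the following classical realization theorem. See Kearton~\cite{Kea}, Levine \cite[\S\S12--14]{Lev} and Trotter~\cite{Tro}.

\begin{Theorem}\label{th:Bl}
Let $H$ be a finitely generated $\Lambda$-module without $\Z$-torsion, on which $\mu$ acts bijectively. Let $\lambda:H\times H\to\Q(t)/\Lambda$ be a non-singular Hermitian form. Then there is an integral matrix $\Theta$ of size $2g\geq0$, with $\Theta-\Theta^T$ unimodular, such that $(H,\lambda)$ is isometric to $\Lambda^{2g}/D\Lambda^{2g}$ with the form $\mu\,x^*D^{-1}y$, where $D=\Theta-t\Theta^T$.
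\end{Theorem}

Let $J$ denote the block diagonal matrix with $g$ blocks $\sm{0&-1\\1&0}$.

\begin{Proposition}\label{prop:present}
Let $A\in\Ub_n$ be such that $A(1)$ is an $n$-cycle, and let $F=(\alpha_1,\dots,\alpha_{n-1})$. Then $A=[(F,0),\Sigma]$ for a Seifert system in which $0$ is a tuple of $2g\geq0$ zero vectors and $\Sigma\equiv\sm{*&0\\0&J}$.
\end{Proposition}
\begin{proof}
Put $r=n-1$ and write $A=1-FQF^\sharp$ as in Lemma~\ref{lm:Q}. Since $A(1)$ is an $n$-cycle, $1-A(1)$ maps $\Z^n/\Z\mathbf 1_n$ isomorphically onto the lattice of vectors with sum zero. So $\det Q(1)=\pm1$. Equation \eqref{eq:Q} gives
\begin{equation}\label{eq:Qinv}
Q^{-1}+(Q^{-1})^\dagger=G,\qquad Q^*(I-GQ)=-tQ.
\end{equation}
As $I-GQ$ is invertible, $Q^*\Lambda^r=Q\Lambda^r$.

Let $H:=\Lambda^r/Q\Lambda^r$. It has no $\Z$-torsion, because $\det Q$ is non-zero modulo every prime. The element $\mu$ acts bijectively on it, because $\mu$ and $\det Q$ generate the unit ideal. The formula $\ell(x,y):=x^*Q^{-1}y$ defines a non-singular form $H\times H\to\Q(t)/\Lambda$. By \eqref{eq:Qinv} we have $t\overline{\ell(y,x)}=-\ell(x,y)$, so $\bar\mu\ell$ is Hermitian.

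Apply Theorem~\ref{th:Bl} to $\bar\mu\ell$, and then replace $\Theta$ by $-\Theta$. We may cancel $\bar\mu$, since all values involved are killed by $\det Q$. This gives an isomorphism $H\to\Lambda^{2g}/D\Lambda^{2g}$ which carries $\ell$ to the form $t\,x^*D^{-1}y$. Represent it by a matrix $C^*$ of size $2g\times r$. Then
$$S_1:=Q^{-1}-CD^{-1}C^\dagger$$
has entries in $\Lambda$. We can take $C\equiv0$, because $\mu$ is surjective on the target. After a change of basis over $\Z$, we also have $D(1)=J$. Define
$$\Sigma:=\begin{pmatrix}S_1&C\\-C^\dagger&D\end{pmatrix}.$$

We have $D^\dagger=-D$, and hence $(CD^{-1}C^\dagger)^\dagger=-CD^{-1}C^\dagger$. With \eqref{eq:Qinv}, this gives $\Sigma+\Sigma^\dagger=\sm{G&0\\0&0}$. The Schur complement of $D$ in $\Sigma$ is $Q^{-1}$. Thus $\det\Sigma=\det D/\det Q$, which is a unit because $D$ and $Q$ present isomorphic modules. Moreover the upper left block of $\Sigma^{-1}$ is $Q$. Therefore $A=[(F,0),\Sigma]$.
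\end{proof}

\subsection{Proof of Theorem~\ref{th:image}}
If $A\oplus I_{N-n}$ is a Burau matrix, then it belongs to $\Ub_N$. It fixes $e_{n+1},\dots,e_N$, so $A\in\Ub_n$.

Conversely, let $A\in\Ub_n$. After multiplying by an element of $\beta(\B_n)$, we may assume that $A(1)$ is an $n$-cycle. Write $A=[(F,0),\Sigma]$ as in Proposition~\ref{prop:present}. If $g=0$, then Proposition~\ref{prop:split} applies. Otherwise we have to remove the zero vectors from the system.

For $1\leq i\leq g$ put $m_i=n+3i$. Let
$$F_0:=(\alpha_{m_1},\alpha_{m_1+1},\dots,\alpha_{m_g},\alpha_{m_g+1}),$$
and let $S_0$ be block diagonal with $g$ blocks $\sm{1&0\\-1&1}$. Then $(F_0,S_0)$ is a Seifert system with $S_0$ admissible, and $F_0^\sharp F=0$. So it suffices to treat
$$A_1:=[F_0,S_0]\,A=[F_1,\Sigma_1],\qquad F_1:=(F,0,F_0),\qquad\Sigma_1:=\Sigma\oplus S_0.$$
Let $\kappa$ and $\nu$ be the matrices of the inclusions of the second and third blocks of coordinates. Thus $F_1\kappa=0$ and $F_1\nu=F_0$. Put $P:=(\Sigma_1^*)^{-1}\kappa+\nu$. Then $P^*\Sigma_1=\kappa^*+S_0\nu^*$, so that
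\begin{equation}\label{eq:P}
P^*\Sigma_1\kappa=I,\qquad P^*\Sigma_1P=\kappa^*(\Sigma_1^*)^{-1}\kappa+S_0\equiv J+S_0.
\end{equation}
Since $\Sigma$ is block diagonal modulo $\mu$, we have $F_1P=F_0+FX$ for a matrix $X\equiv0$. In particular $(F,F_1P)$ is split, and it has the same span as $(F,F_0)$.

The diagonal blocks of $-(J+S_0)$ are $\sm{-1&1\\0&-1}$. So the rows of $(0,-P^*\Sigma_1P)$ are congruent to the rows of $(F,F_1P)$ with indices $m_i+1$ and $m_i+2$. Corollary~\ref{cor:frames} with $T=I$ gives a tuple $Y$ such that $(F,F_0,Y)$ is split, $(Y,I)$ is a Seifert system, and $Y^\sharp F_1P=-P^*\Sigma_1P$. We have
$$[Y,I]\,A_1=[F_2,\Sigma_2],\qquad F_2:=(F_1,Y),\qquad\Sigma_2:=\begin{pmatrix}\Sigma_1&0\\Y^\sharp F_1&I\end{pmatrix}.$$
Put $P_1:=\sm{P\\I}$. Then $P_1^*\Sigma_2P_1=P^*\Sigma_1P+Y^\sharp F_1P+I=I$. Let
$$P_2:=\sm{I\\0}-P_1P_1^*\Sigma_2\sm{I\\0}.$$
The matrix $(P_1,P_2)$ is invertible, and the columns of $P_2$ form a basis of $\ker(P_1^*\Sigma_2)$. By Lemma~\ref{lm:rules}(c),
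\begin{equation}\label{eq:last}
[Y,I]\,A_1=[F_2P_2,\,P_2^*\Sigma_2P_2]\ [F_2P_1,I].
\end{equation}

\begin{Claim}
The tuple $F_2P_2$ is split.
\end{Claim}
\begin{proof}
Regard $F_2$ as a linear map. Its image is the direct summand of $\Lbb$ with basis $(F,F_0,Y)$, and its kernel is spanned by the columns of $\sm{\kappa\\0}$. By \eqref{eq:P} and the equality $F_1\kappa=0$, we have $P_1^*\Sigma_2\sm{\kappa\\0}=I$. So $\ker(P_1^*\Sigma_2)$ is a complement of $\ker F_2$, and $F_2$ maps it isomorphically onto the image of $F_2$.
\end{proof}

The first factor on the right of \eqref{eq:last} lies in $\Bcal$ by Proposition~\ref{prop:split}. The second factor and $[Y,I]$ lie in $\Bcal$ by Lemma~\ref{lm:rules}(d). Hence $A_1\in\Bcal$, and so $A\in\Bcal$. \qed

\section{Proof of arithmeticity}\label{sec:arith}
\subsection{The criterion}
We use the following theorem of Raghunathan~\cite{Rag} and Venkataramana~\cite{V94}, in the form recalled in~\cite{V14}.

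\begin{Theorem}\label{th:RV}
Let $\mathbf G$ be an absolutely almost simple group over a number field $k$, and assume that the sum of its ranks at the archimedean places is at least $2$. Let $U^+$ and $U^-$ be the unipotent radicals of two opposite proper parabolic $k$-subgroups. Then any finite index subgroups of $U^+(\mathcal O_k)$ and $U^-(\mathcal O_k)$ generate a finite index subgroup of $\mathbf G(\mathcal O_k)$.
\end{Theorem}

Let $\theta$ be as in Theorem~\ref{th:arith}. Put $K=\Q(\theta)$ and $k=\Q(\theta+\theta^{-1})$. The kernel of $\Lambda\to\Z[\theta]$ is generated by an element $f$ with $f=\bar f$. On $\Lbb_n\otimes K$, the form $(\cdot,\cdot)/(1+\theta)$ is Hermitian with respect to $K/k$. It is non-degenerate, since the Gram determinant of $\alpha_1,\dots,\alpha_{n-1}$ is $1+\theta+\dots+\theta^{n-1}$.

Let $\mathbf G$ be its special unitary group. By Kronecker's theorem, some conjugate of $\theta$ lies off the unit circle. At the corresponding place of $k$, the group $\mathbf G$ becomes $\SL_{n-1}$. So the rank hypothesis holds for $n\geq4$.

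\subsection{A root and an isotropic vector}
\begin{Lemma}\label{lm:iso}
There are an integer $m$, a vector $w\in\Lbb_m$ and a root $x$ such that $x+w$ is a root and, at $t=\theta$,
$$w\neq0,\qquad(w,w)=(x,w)=0.$$
Moreover, the last non-zero entry of $x$ is a unit of index greater than $m$.
\end{Lemma}
\begin{proof}
Consider an embedding of $K$ with $|\theta|=1$. The Hermitian form on $\Lbb_m$ is tridiagonal, with diagonal entries $1$ and adjacent entries of modulus $|1+\theta|^{-1}>1/2$. It is therefore indefinite for large $m$. Take $m\geq4$ large enough for all such embeddings. By the Hasse--Minkowski theorem, $\Lbb_m\otimes K$ has a non-zero isotropic vector. Clear denominators and lift it to $w_1\in\Lbb_m$.

We have $(w_1,w_1)=fd$ with $d=d^\dagger$. Since $\dagger$ permutes the monomials without fixed points, $d=s+s^\dagger$ for some $s\in\Lambda$. Let $a$ be a coordinate of $w_1$ in the basis $(\alpha_i)$ with $a(\theta)\neq0$, and choose $b_0\in\Lambda^m$ with $(w_1,b_0)=\bar a$.

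Apply Proposition~\ref{prop:interp} to $e_{m+1}+\mu\lambda b_0\in\Lambda^{m+1}$, where $\bar\lambda=-t^{-1}\bar afs$. We get a root $x$ with $(x,w_1)=-\bar\mu a\bar afs$. Put $w:=\mu a\bar aw_1$ and $\rho:=\mu\bar\mu(a\bar a)^2f$. Then
$$(x,w)=-\rho s,\qquad(w,x)=-\rho s^\dagger,\qquad(w,w)=\rho(s+s^\dagger).$$
So $x+w$ is a root. All three values vanish at $\theta$, and $w$ does not.
\end{proof}

\begin{Lemma}\label{lm:span}
For all large $n$ there is a set $\Xcal\subset\Lbb_n$ of roots containing $x$, with $R_y\in\beta(\B_n)$ for all $y\in\Xcal$, such that at $t=\theta$:
\begin{itemize}
\item[(i)] $\Xcal$ spans the orthogonal complement $w^\perp$ of $w$ in $\Lbb_n\otimes K$;
\item[(ii)] the graph on $\Xcal$ joining non-orthogonal roots is connected.
\end{itemize}
\end{Lemma}
\begin{proof}
The map $\Lbb_n\otimes K\to K^m$ given by the first $m$ entries is onto, and its kernel is spanned by $\alpha_{m+1},\dots,\alpha_{n-1}$. The space $w^\perp$ is the preimage of the hyperplane $\Pi=\{b\in K^m:(w,b)=0\}$, which contains $\mathbf 1_m$.

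Choose $b_1,\dots,b_l\in\Lambda^m$ whose specializations span $\Pi$. Proposition~\ref{prop:interp}, applied to $e_{m+1}+\mu b_i$, gives roots $x_i$ whose first $m$ entries agree with $\mu b_i$ modulo $\Lambda\mathbf 1_m$. There is also a root $x_0=(\mu^{[m]},1,p,0,\dots)$ with $p$ a unit. To obtain it from $\alpha_1$, pass the second entry to the right under $m$ zeros, and then pass these zeros to the left under the first entry.

Let $\Xcal=\{x,x_0,\dots,x_l,\alpha_{m+1},\dots,\alpha_{n-1}\}$. For large $n$ the reflections lie in $\beta(\B_n)$, and (i) holds. Each of $x,x_0,\dots,x_l$ ends with a unit entry of some index $M>m$, so it pairs non-trivially with $\alpha_M$. This gives (ii) once $n$ exceeds all these indices.
\end{proof}

\subsection{Proof of Theorem~\ref{th:arith}}
By Theorem~\ref{th:roots}, we have $R_{x+w}\in\beta(\B_n)$ for large $n$. Fix $n$ for which this holds and Lemma~\ref{lm:span} applies, specialize at $t=\theta$, and put $\Gamma=\beta_\theta(\B_n)$.

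Let $U$ be the unipotent radical of the stabilizer of the line $Kw$ in $\mathbf G$, and let $W:=w^\perp/Kw$. Define $\chi:U(k)\to W$ by
$$u(y)=y+(\chi(u),y)\,w\qquad\text{for }y\in w^\perp.$$
This identifies $W$ with the abelianization of $U(k)$. If $\gamma\in\Gamma$ fixes $w$, then $\chi(\gamma u\gamma^{-1})=\gamma\chi(u)$.

For $y\in w^\perp$ we have $R_{x+w}y=R_xy-(x,y)w$. Therefore $\tau:=R_{x+w}R_x^{-1}$ belongs to $\Gamma\cap U$, and $\chi(\tau)=\theta x\neq0$.

\begin{Claim}
The set $\chi(\Gamma\cap U)$ spans $W$ over $\Q$.
\end{Claim}
\begin{proof}
Its span $W_0$ is stable under the reflections $R_y$, $y\in\Xcal$. The reflection $R_y$ acts on $Ky$ as multiplication by $-\theta$. So if $W_0\cap Ky\neq0$, then $Ky\subset W_0$. In that case, for $y'\in\Xcal$ with $(y',y)\neq0$, the space $W_0$ contains $R_{y'}y-y$, a non-zero multiple of $y'$. Starting from $x$ and using Lemma~\ref{lm:span}, we get $W_0=W$.
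\end{proof}

It follows that $\Gamma\cap U$ is Zariski dense in the unipotent group $\mathrm{Res}_{k/\Q}U$. Hence it is commensurable with $U(\mathcal O_k)$.

Choose $i$ with $(\alpha_i,w)\neq0$, and let $\gamma=\beta_\theta(\sigma_i)$. Then $(w,\gamma w)=-(\alpha_i,w)(w,\alpha_i)\neq0$. So the stabilizers of the isotropic lines $Kw$ and $K\gamma w$ are opposite parabolic subgroups, and $\Gamma$ contains a lattice in the unipotent radical of each. Theorem~\ref{th:RV} completes the proof. \qed

\end{document}
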